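\documentclass[11pt,a4paper,leqno]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\id}{{\rm id}}
\newcommand{\ol}{\overline}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newenvironment{pf}{\par\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}

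\begin{document}
\title{Bounds for the real multiplication of a Teichm\"uller curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\footnotesize {\bf Abstract}.
By a theorem of M\"oller, the Jacobians over a Teichm\"uller curve have a factor with real multiplication by the trace field. We make this theorem quantitative. If the field has degree at least three, then the discriminant of the order that acts and the degree of the splitting isogeny are at most $g^{cg^3}$ in genus $g$. The Euler characteristics of all these curves add up to at most $g^{cg}$ in absolute value, which is optimal up to the constant $c$. For quadratic fields the same bounds hold outside at most $g^{cg}$ orbit closures of dimension four.}
\end{quote}

\section*{Introduction}

Let $(X,\omega)$ be a translation surface of genus $g\ge 2$ whose Veech group $\Gamma$ is a lattice, and let $C=\HH/\Gamma$ be its Teichm\"uller curve. Write $K$ for the trace field of $\Gamma$ and $r$ for its degree. M\"oller proved (\cite{Mo06a} Thm.~2.7) that $K$ is totally real and that along $C$ the Jacobian is isogenous to a product $A_1\times A_2$, where $A_1$ has dimension $r$ and real multiplication by $K$, with $\omega$ as an eigenform. Filip \cite{Fi16} extended this to all $\GL_2^+(\RR)$-orbit closures. These theorems do not say which fields, orders and isogenies can occur in a given genus.

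For $r\le2$ infinitely many do. Square-tiled surfaces give isogenies of unbounded degree, and every real quadratic field occurs in $\Omega M_2(2)$ (\cite{McM03}). The second phenomenon is shared by all orbit closures of dimension four whose tangent space is rational and symplectic. We call these {\em rank two loci}. We call a Teichm\"uller curve {\em isolated} if $r\ge2$ and it lies in no rank two locus. Every Teichm\"uller curve with $r\ge3$ is isolated.

After partial results, among them \cite{MW15} and \cite{BHM16}, Eskin, Filip and Wright \cite{EFW18} proved that each genus has only finitely many isolated curves and rank two loci. Their proof rests on equidistribution and gives no bound. Baldi and Urbanik \cite{BU24} found a proof by functional transcendence, together with an algorithm. We know of no previous estimate in terms of $g$.

Throughout, $c$ denotes an absolute constant, which may change from one occurrence to the next. We obtain the following form of M\"oller's theorem.

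\medskip\noindent{\bf Theorem \ref{RM}.}
Over an isolated Teichm\"uller curve in genus $g$, in particular whenever $r\ge3$, there is an isogeny $A_1\times A_2\to\Jac(X)$ of degree at most $g^{cg^3}$, such that $A_1$ has dimension $r$ and real multiplication, with eigenform $\omega$, by an order in $K$ of discriminant at most $g^{cgr^2}$.

\medskip
This is deduced from an estimate for all isolated curves together, whose order of growth is the correct one. Let $\chi(C)$ be the orbifold Euler characteristic.

\medskip\noindent{\bf Theorem \ref{volume}.}
The sum of $|\chi(C)|$ over all isolated Teichm\"uller curves in genus $g$ is at most $g^{cg}$. The number of these curves and the number of rank two loci are at most $g^{cg}$, too. For large $g$ the curves with $r=3$ alone contribute at least $g^{g/3}$ to the sum.

\medskip
It follows that a Veech surface with $r\ge3$ has at most $g^c$ periodic points (Cor.~\ref{periodic}). We do not know whether the exponents in Theorem \ref{RM} are optimal, see Remark \ref{last}.

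In period coordinates a Teichm\"uller curve is a projective line. We consider the variety of all complex lines along which as many flat endomorphisms preserve the Hodge filtration as along $C$. In Section 2 we show that the tautological plane of an isolated curve extends to a local system on this variety. In Section 3 we bound its degree. The point there is that a number of derivatives polynomial in $g$ suffices for a B\'ezout inequality, even if these derivatives do not cut out the variety.

The use of the Galois conjugate planes as an obstruction is due to Matheus and Wright \cite{MW15}, and algebraic foliations were applied to the finiteness problem in \cite{BU24}. One step below is adapted from the proof of the Ax--Schanuel theorem in \cite{BCFN}. We do not use measure classification or equidistribution.

\section{Setup}

\subsection{Lines in a stratum}

Let $B$ be a projectivized stratum in genus $g$, with numbered zeros $\Sigma=\{z_1,\dots,z_n\}$ of orders $m_1,\dots,m_n$. We treat $B$ and the spaces over it as Deligne--Mumford stacks, so fundamental groups and degrees are taken in the orbifold sense. The spaces $H=H^1(X,\Sigma;\CC)$ have dimension $N=2g+n-1<4g$. They form a flat bundle $\cH$, which underlies an admissible variation of mixed Hodge structures over $\QQ$. Near a base point we identify its fibres with $H$, and we identify $B$ with an open subset of $\PP(H)$.

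The intersection form on $H^1(X)$ induces an alternating form $\langle\cdot,\cdot\rangle$ on $H$. The classes of holomorphic forms make up an isotropic subbundle $F\subset\cH$ of rank $g$. Its fibres inject into $H^1(X)$ and contain no non-zero real vector.

A subspace $L\subset H$ is {\em symplectic} if the form is non-degenerate on it. Then $H=L\oplus L^\perp$. We let $\pi_L$ be the projection to $L$ and let $\Sp(L)$ act trivially on $L^\perp$. This group contains $\iota_L=1-2\pi_L$. Its Lie algebra is spanned by the maps $N_v=\langle\cdot,v\rangle v$ for $v\in L$. We say that $L$ is {\em Hodge at} $x\in B$ if $\pi_LF_x\subset F_x$. This holds if and only if $F_x\cap L$ is Lagrangian in $L$, and it is a closed condition.

Let $P\to B$ be the bundle of pairs $([\omega],\ell)$, where $\ell\subset H$ is a complex plane containing $\omega$. Its dimension is less than $8g$. The curves along which $\ell$ is flat are the leaves of a non-singular algebraic foliation of $P$. In a small flow box the leaves are parametrized by an open subset of the Grassmannian of planes in $H$, and we denote a local leaf by the corresponding plane.

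\subsection{Monodromy groups}

For a normal irreducible variety $S$ with a morphism to $B$, let $G(S)\subset\GL(H)$ be the identity component of the Zariski closure of the monodromy group. It is defined over $\QQ$. It does not change if we replace $S$ by a normal irreducible variety dominating $S$.

\begin{Lemma}\label{transv}
Let $L$ be symplectic, defined over $\RR$ and Hodge at $x$. Let $v=v'+v''$ with non-zero real vectors $v'\in L$ and $v''\in L^\perp$. Then $(1+sN_v)L$ is not Hodge at $x$ for any $s\ne0$.
\end{Lemma}
\begin{pf}
Suppose that $y\in L$ and $(1+sN_v)y\in F_x$. The component $s\langle y,v'\rangle v''$ in $L^\perp$ also lies in $F_x$, so $\langle y,v'\rangle=0$. Hence $F_x\cap(1+sN_v)L\subset F_x\cap L\cap v'^\perp$. The latter is a proper subspace of the Lagrangian $F_x\cap L$, because $v'\notin F_x$.
\end{pf}

\begin{Lemma}\label{fixed}
Let $G=G(S)$ and let $L$ be symplectic and defined over $\RR$.
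\begin{itemize}
\item[a)] If $G$ preserves $L$ and contains $\iota_L$, then $L$ is Hodge along $S$.
\item[b)] If $G$ contains $\Sp(L)$ and $L$ is Hodge near the base point of $S$, then $G$ preserves $L$.
\end{itemize}
\end{Lemma}
\begin{pf}
a) We may assume that $S$ is smooth and that its monodromy lies in $G$. By the theorem of the fixed part (\cite{SZ85} Prop.~4.19), the algebra $\End_G(H)$ is a mixed Hodge substructure of $\End(H)$ at every point. Its elements commute with $\iota_L$, so $\pi_L$ is one of its finitely many central idempotents. Deligne's bigrading defines an action of a connected torus by algebra automorphisms, and this action must fix $\pi_L$. Thus $\pi_L$ has type $(0,0)$ and preserves $F$.

b) By analytic continuation $\gamma L$ is Hodge at the base point for every $\gamma$ in the monodromy group, hence for every $\gamma\in G$. If $G$ does not preserve $L$, we find $\gamma\in G(\RR)$ near the identity and a real $y\in L$ such that $v=\gamma y$ has non-zero components in both $L$ and $L^\perp$. Then $1+N_v=\gamma(1+N_y)\gamma^{-1}$ lies in $G$, contradicting Lemma \ref{transv}.
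\end{pf}

\subsection{Teichm\"uller curves}\label{curves}

Number the zeros of a Veech surface and let $L_1\subset H$ be spanned by $\omega$ and $\ol\omega$. The leaf $\widehat C\subset P$ through $([\omega],L_1)$ is an algebraic curve which covers $C$.

Let $\phi$ be an affine diffeomorphism whose derivative is hyperbolic, with eigenvalues $\rho>1$ and $\rho^{-1}$ and trace $t$. Then $K=\QQ(t)$, the eigenvalues $\rho^{\pm1}$ of $\phi^*$ on $H^1(X)$ are simple, and all the others have modulus strictly between $\rho^{-1}$ and $\rho$ (\cite{KS00} Appendix, \cite{McM03} Thm.~5.3). The same holds on $H$, since $\phi^*$ has finite order on the kernel of $H\to H^1(X)$.

Therefore $L_1$ is the eigenspace for $t$ of the self-adjoint operator $\phi^*+(\phi^*)^{-1}$. Its Galois conjugates $L_1,\dots,L_r\subset H$ are mutually orthogonal symplectic planes. They are defined over $\RR$, since $K$ is totally real. For the next lemma compare \cite{EFW18} Section 4 and \cite{Mo06b}.

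\begin{Lemma}\label{mono}
The group $G(\widehat C)$ preserves each $L_i$ and contains $\Sp(L_i)$. Each $L_i$ is Hodge along $\widehat C$.
\end{Lemma}
\begin{pf}
The group $G=G(\widehat C)$ preserves $L_1$ and maps onto $\SL(L_1)$. So the simply connected cover of a maximal semisimple subgroup of $G$ has a factor mapping isomorphically onto $\SL(L_1)$. We claim that this factor acts trivially on $L_1^\perp$.

The image of $G$ in $\GL(H^1(X))$ is semisimple (\cite{De71} 4.2.9), and $G$ acts trivially on the kernel of $H\to H^1(X)$. If the claim fails, some composition factor of $L_1^\perp$ thus has the form ${\rm Sym}^kL_1\otimes U$, where $k\ge1$ and the remaining factors act on $U$ with determinant one. Replace $\phi$ by a power with $\phi^*\in G$. It then has an eigenvalue of modulus at least $\rho$ on $L_1^\perp$, which is impossible.

Hence $\Sp(L_1)\subset G$. Galois conjugation and Lemma \ref{fixed} a) give the rest.
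\end{pf}

By a {\em rank two locus} we mean a closed irreducible subvariety $M\subset B$ whose local branches are open subsets of spaces $\PP(V)$, with $V\subset H$ rational, symplectic and of dimension four. A Teichm\"uller curve in $M$ has $L_i\subset V$ for all $i$, hence $r\le2$. Those with $r=2$ are dense in $M$ (\cite{EFW18} Thm.~1.7, which follows McMullen's construction). We let $\widehat M\subset P$ be the five-dimensional variety of pairs $([\omega],\ell)$ with $[\omega]\in M$ and $\ell\subset V$.

\section{Deformations of the splitting}\label{defo}

For a leaf $\ell$ of $P$ we consider the algebra
$$\fa(\ell)=\{u\in\End(H): \text{the flat extension of $u$ preserves $F$ along $\ell$}\}.$$
For $1\le e\le N^2$ let $Y_e\subset P$ be the union of the leaves with $\dim\fa(\ell)\ge e$.

We need equations for $Y_e$. Recall the Wronskian criterion: if at most $k$ vector-valued holomorphic functions on a disc are linearly independent, so are their $k$-jets at a general point. Write $J^k\cE$ for the bundle of $k$-jets, along the leaves, of sections of a bundle $\cE$. An endomorphism of a fibre of $\cH$ extends flatly and then induces a local section of $\Hom(F,\cH/F)$. Taking jets we obtain a map of algebraic vector bundles $\Theta$ and its exterior powers,
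\begin{equation}\label{theta}
\Theta:\End(\cH)\to J^{N^2}\Hom(F,\cH/F),\qquad f_e=\wedge^{N^2-e+1}\Theta.
\end{equation}
The kernel of $\Theta$ contains $\fa(\ell)$, with equality at a general point of $\ell$. So $Y_e$ is the union of the leaves on which $f_e$ vanishes identically. It is the common zero set of all jets of $f_e$, hence Zariski closed.

Fix a Teichm\"uller curve $C$ and a base point $(x,L_1)\in\widehat C$, and put $e=\dim\fa(L_1)$. We regard the planes near $L_1$ as graphs, that is, as points of $\Hom(L_1,L_1^\perp)$. The local leaves in $Y_e$ form a closed analytic subset $Y$ of a small ball around the origin. We choose the ball so small that the irreducible components of $Y$ correspond to those of its germ at the origin. As $\ell\in Y$ tends to $L_1$, every limit of $\fa(\ell)$ is contained in $\fa(L_1)$. Hence $\dim\fa(\ell)=e$ near $L_1$, and we may assume that
$$\fA=\{(\ell,u):\ell\in Y,\ u\in\fa(\ell)\}\subset\Hom(L_1,L_1^\perp)\times\End(H)$$
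is a vector bundle over $Y$. The group $G(\widehat C)$ acts linearly on the space on the right.

\begin{Lemma}\label{symm}
The vector fields of the Lie algebra of $G(\widehat C)$ are tangent to every irreducible component of $Y$ and of $\fA$. If $L$ is a sum of some of the $L_i$, and if $\ell\in Y$ is close to $L_1$ and contained in $L$ or in $L^\perp$, then $L$ is Hodge along $\ell$.
\end{Lemma}
\begin{pf}
Continuing nearby leaves along a loop in $\widehat C$ shows that the germs of $Y$ and $\fA$ at the origin are invariant under the monodromy. Modulo any power of the maximal ideal, their ideals are therefore invariant under $G(\widehat C)$. By Krull's intersection theorem the ideals are stable under its Lie algebra. The local flows thus preserve both sets and each of their components.

The involution $\iota=\iota_L$ lies in a compact connected subgroup of $\prod\Sp(L_i)$, so it preserves the germ of $\fA$. It fixes $\ell$, hence it normalizes $\fa(\ell)$. Since $\pi_L\in\fa(L_1)$ by Lemma \ref{mono}, there is an element $u\in\fa(\ell)$ close to $\pi_L$. Then $u'=(u+\iota u\iota)/2\in\fa(\ell)$ preserves $L$ and $L^\perp$, with eigenvalues near $1$ on $L$ and near $0$ on $L^\perp$. So $\pi_L$ is a polynomial in $u'$ and belongs to $\fa(\ell)$.
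\end{pf}

\begin{Prop}\label{dich}
If $C$ is isolated, then every $\ell\in Y$ close to $L_1$ is contained in $L_2^\perp$.
\end{Prop}
\begin{pf}
Suppose that there are $\ell_j\in Y$ tending to the origin whose components in $\Hom(L_1,L_2)$ are non-zero. Put $V=L_1\oplus L_2$.

Choose a basis $v_+,v_-$ of $L_2$ such that, along a subsequence, the component of $\ell_j$ in $\Hom(L_1,\CC v_+)$ is non-zero. Apply the flow $v_\pm\mapsto \exp(\pm s)v_\pm$ in $\Sp(L_2)$ to $\ell_j$ until this component has a fixed small norm. The other components do not grow, so we stay in the ball and hence in $Y$. In the limit we find a point of $Y$ which is a map $L_1\to L_2$ of rank one.

Such maps form one orbit of $\Sp(L_1)\times\Sp(L_2)$, and this orbit meets the ball in a connected set. So $Y$ contains all small maps of rank one. Their graphs sweep out a neighbourhood $U$ of $x$ in $\PP(V)$. By Lemma \ref{symm}, the space $V$ and the planes $L_i$ for $i\ge3$ are Hodge on $U$.

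{\em The case $r=2$.} Here $\pi_V$ is rational, and it is a morphism of mixed Hodge structures at the points of $U$. The connected components of the locus of Hodge classes of an admissible variation are algebraic and finite over the base (\cite{BPS10}). On the component through $(x,\pi_V)$, the algebraic condition $\pi_V\omega=\omega$ defines precisely $U$ near $x$. So $U$ is a branch of an algebraic subvariety, which is a rank two locus by analytic continuation. It contains $C$, a contradiction.

{\em The case $r\ge3$.} Following \cite{BCFN}, we use a bundle of frames. Consider the variety of pairs $(y,\gamma)$, where $y\in B$ and $\gamma:H\to\cH_y$ is an isomorphism with $y\in\PP(\gamma V)$. In a flat trivialization, $\gamma$ is a submersion from this variety to $\GL(H)$. The form $\theta=\gamma^{-1}d\gamma$ is globally defined and algebraic, and its kernel is a foliation. The set $U\times\{\id\}$ is an open piece of a leaf. Let $R$ be its Zariski closure.

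Algebraic vector fields in $\ker\theta$ preserve the ideal of $R$. So $R$ and its singular locus are unions of leaves, and $U\times\{\id\}$ lies in the smooth locus $R^\circ$. The subspace $\theta(TR^\circ)\subset\End(H)$ depends algebraically on the point and is constant along leaves. As one leaf is Zariski dense, it is a constant subspace $\fh$. Near $(x,\id)$, the variety $R$ is therefore the preimage of an integral manifold of the left invariant distribution $\fh$. Thus $\fh$ is a Lie algebra, and $R$ is locally given by $\gamma\in\exp\fh$. The plane $\gamma L_3$ is Hodge at $y$ for $(y,\gamma)\in U\times\{\id\}$, so it meets $F_y$ non-trivially on all of $R$. In particular,
\begin{equation}\label{star}
\text{if $u\in\fh$ is small and $uL_1=0$, then $\exp(u)L_3$ meets $F_x$ non-trivially.}
\end{equation}

Let $G=G(R^\circ)$, with Lie algebra $\fg$. Integrating $\theta$ along loops shows that the monodromy of $R^\circ$ lies in the connected Lie group with Lie algebra $\fh$. A linear Lie algebra and its algebraic hull have the same derived algebra, so $[\fg,\fg]\subset\fh$. Moreover $G\supset G(\widehat C)$, because the Zariski closure of $(U\cap\PP(L_1))\times\{\id\}$ in $R^\circ$ dominates the Teichm\"uller curve. Hence $N_v\in[\fg,\fg]\subset\fh$ for all $v$ in the closure of $G\cdot L_3$.

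We claim that $G\cdot L_3\subset L_1\oplus L_3$. Otherwise an element of $G(\RR)$ near the identity maps a real vector of $L_3$ to a sum $v_1+v'+v''$, with $v_1\in L_1$ and non-zero $v'\in L_3$ and $v''\in(L_1\oplus L_3)^\perp$. Contracting $v_1$ by $\Sp(L_1)$, we get $N_v\in\fh$ for $v=v'+v''$. Now (\ref{star}) contradicts Lemma \ref{transv}.

The span of $G\cdot L_3$ is therefore $L_3$ or $L_1\oplus L_3$. In the first case $G$ also preserves the Galois conjugate $L_1$. So $G$ preserves one of the spaces $L=L_1$ or $L=L_1\oplus L_3$, which is then Hodge on $U$ by Lemma \ref{fixed} a). Take a small real $v\ne0$ in $L_2$. At the point $[\omega+v]\in U$ the real vector $v=(1-\pi_L)(\omega+v)$ lies in $F$, which is impossible.
\end{pf}

An irreducible component $Y'$ of $Y$ determines a branch of an irreducible component $Z$ of $Y_e$, hence a base point in the normalization $Z^\nu$. If $Y'$ contains a local leaf of a Teichm\"uller curve $C'$, this leaf lifts to a curve in $Z^\nu$ dominating $\widehat C'$. Hence $G(\widehat C')\subset G(Z^\nu)$.

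\begin{Prop}\label{extend}
Let $M$ be an isolated Teichm\"uller curve or a rank two locus. There are an integer $e$, a component $Z$ of $Y_e$ and a branch of $Z$ containing a branch $\{\ell\subset V\}$ of $\widehat M$, such that $G(Z^\nu)$ preserves $V$ and contains $\Sp(V)$.
\end{Prop}
\begin{pf}
Let first $M=C$ be an isolated curve, so that $V=L_1$. Take any component $Y'$ of $Y$. The group $G(Z^\nu)$ contains all $\Sp(L_i)$. By Prop.~\ref{dich} and Lemma \ref{symm}, the plane $L_2$ is Hodge near the base point of $Z^\nu$. By Lemma \ref{fixed} b) the group preserves $L_2$, hence also its conjugate $L_1$.

Now let $M$ be a rank two locus. Among the Teichm\"uller curves with $r=2$ in $M$, choose $C$ such that $e=\dim\fa(L_1)$ is minimal. Then $V=L_1\oplus L_2$. The planes $L_1'$ of these curves are dense among the real planes in $V$ near $L_1$. So some component $Y'$ of $Y$ contains all planes in $V$ near $L_1$.

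We apply Lemma \ref{symm} at each of these $L_1'$. For $v\in L_1'$, the vector field $N_v$ is tangent to the irreducible set $\fA|_{Y'}$ near $(L_1',0)$, hence everywhere. Also $N_v$ lies in the Lie algebra of $G(Z^\nu)$. These $N_v$ span the Lie algebra of $\Sp(V)$. Thus $\Sp(V)\subset G(Z^\nu)$, and $\fA|_{Y'}$ is locally invariant under $\Sp(V)$.

Given $\ell\in Y'$ close to $L_1$, choose $\gamma\in\Sp(V)$ near the identity with $\pi_V\ell=\gamma L_1$. Then $\gamma^{-1}\ell\subset L_2^\perp$, so $\pi_{L_2}\in\fa(\gamma^{-1}\ell)$ by Lemma \ref{symm}. By invariance, the plane $\gamma L_2=V\cap\ell^\perp$ is Hodge along $\ell$.

Fix a point $y=[w]$ of $\ell$ near $x$ and move $\ell$ by the stabilizer of $\pi_Vw$ in $\Sp(V)$. The resulting leaves still pass through $y$, and $V\cap\ell^\perp$ runs through an open set of planes in the three-dimensional space $V\cap w^\perp$. All these planes meet $F_y$ non-trivially, which forces $\dim(F_y\cap V)\ge2$. So $V$ is Hodge near the base point of $Z^\nu$, and Lemma \ref{fixed} b) applies.
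\end{pf}

\section{Degrees}

\subsection{A B\'ezout inequality for leaves}

Let $S$ be an integral proper Deligne--Mumford stack of dimension $d$ with a nef line bundle $\alpha$. For an irreducible $Z\subset S$ put $\deg Z=\alpha^{\dim Z}\cdot\ol Z$. We say that a vector bundle $\cE$ has {\em size at most} $w$ if $\cE^\vee\otimes\alpha^{\otimes w}$ is nef. This property passes to subbundles and extensions, and sizes add under tensor products.

Given a non-zero section of $\cE$, blow up its zero scheme. We call the images in $S$ of the components of the exceptional divisor {\em distinguished}. Every irreducible component of the zero set is distinguished. The following inequality is standard, see \cite{Fu98} Section 12.3 and \cite{La04} Section 10.5.

\begin{Lemma}\label{bezout}
If $\cE$ has size at most $w$, where $w\ge1$, then the degrees of the distinguished varieties of a section add up to at most $w^d\deg S$.
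\end{Lemma}
\begin{pf}
Let $E$ be the exceptional divisor and $h$ the pullback of $w\alpha$. The line bundle $h-E$ is a quotient of the pullback of $\cE^\vee\otimes\alpha^{\otimes w}$, so it is nef. Hence
$$h^d\ \ge\ h^d-(h-E)^d\ =\ \sum_{j=0}^{d-1}E\cdot h^j\cdot(h-E)^{d-1-j}.$$
Each component of $E$ contributes non-negatively to each term. A component with image $Z$ contributes at least $\deg Z$ to the term $j=\dim Z$, since $-E$ is ample on the fibres of the blowup.
\end{pf}

Let $\cN$ be a line bundle and $\partial:\mathcal O_S\to\cN$ a derivation, without zeros on a smooth dense open subset $S^\circ$. Given a section $f$ of $\cE$, the local expressions $(f,\partial f,\dots,\partial^kf)$ define a section $j^kf$ of a bundle $J^k\cE$ on $S$. This bundle is a successive extension of the bundles $\cE\otimes\cN^{\otimes i}$ for $0\le i\le k$.

\begin{Lemma}\label{leaves}
Let $f\ne0$, and let $Z$ be an irreducible component of the union of the leaves in $S^\circ$ on which $f$ vanishes identically. Then $\ol Z$ is distinguished for $j^df$.
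\end{Lemma}
\begin{pf}
Near a general point of $Z$ choose a flow box $\Delta\times U$, with coordinates $(\tau,y)$ and $\partial=\partial/\partial\tau$, in which $Z=\Delta\times Z_0$. Expand $f=\sum f_k(y)\tau^k$. After shrinking $U$, the ideal generated by the entries of all $f_k$ is generated by those of $f_0,\dots,f_m$ for some $m$. Its zero set is $Z_0$.

Let $\beta$ be the normalized blowup of this ideal and $E_0$ a component of the exceptional divisor that dominates $Z_0$. Near a general point of $E_0$ we can write
$$f(\tau,\beta(b))=h(b)\,\varphi(\tau,b),$$
where $h$ generates the pulled back ideal and $\varphi=\sum\varphi_k(b)\tau^k$ is holomorphic.

The map $b\mapsto(\beta(b),[\varphi_0(b):\dots:\varphi_m(b)])$ is finite, so its restriction to $E_0$ is an immersion at a general point. Let $b_1,\dots,b_q$ be coordinates on the fibre of $E_0\to Z_0$ at this point. Then $\varphi,\partial\varphi/\partial b_1,\dots,\partial\varphi/\partial b_q$ are linearly independent functions of $\tau$. As $q<d$, their $d$-jets at a general $\tau$ are independent too. Consequently
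$$(\tau,b)\longmapsto\bigl(\tau,\beta(b),[j^d\varphi(\tau,b)]\bigr)$$
is generically an immersion on $\Delta\times E_0$, which has dimension $d-1$.

Since $j^df=h\,j^d\varphi$, the image lies in the closure of the graph of $[j^df]$. This closure is the blowup of the zero scheme of $j^df$. The image lies over $Z$ and dominates it, and $j^df$ vanishes on $Z$. Its Zariski closure is therefore a component of the exceptional divisor with image $\ol Z$.
\end{pf}

\subsection{The compactified space of lines}

The bundle $\cH$ has a canonical extension to $\ol M_{g,n}$, with a logarithmic connection whose residues are nilpotent. We keep the name $\cH$. The Hodge bundle $F$ is a subbundle, and $\cH/F$ is an extension of $F^\vee$ by a trivial bundle. Let
$$Q\to\PP(F)\to\ol M_{g,n}$$
be the bundle of flags $\xi\subset\cT\subset\cH$, where $\xi\subset F$ is a line and $\cT$ a plane. Its dimension is less than $10g$, and $P$ is locally closed in it. Writing line bundles additively, we put
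$$\lambda=\det F,\qquad a=\lambda-\xi,\qquad b=2\lambda-\det\cT,\qquad \alpha=a+b+\kappa,$$
where $\kappa=\kappa_1$ is the usual ample class on $\ol M_{g,n}$. All degrees will refer to $\alpha$.

Recall (see \cite{ACG11}) that $F$ and the cotangent classes $\psi_i$ are nef, that $\kappa-\psi_i$ is the pullback of $\kappa$ under the map forgetting $z_i$, and that $\kappa-\lambda=11\lambda-\delta$ is nef on $\ol M_g$. Hence $\kappa-\psi_i$ and $\kappa-\lambda$ are nef on $\ol M_{g,n}$.

The bundle $F^\vee\otimes\lambda=\wedge^{g-1}F$ is nef, and so are $\cH\otimes\lambda$ and $\cH^\vee\otimes\lambda$. Passing to quotients and determinants shows that $a$, $\cT^\vee\otimes\lambda$ and $b$ are nef. As $a$ and $b$ are relatively ample for the two projections, $\alpha$ is ample. Using $\cT\otimes b=\cT^\vee\otimes\lambda^{\otimes2}$, we find that
\begin{equation}\label{sizes}
\cH,\ \ \cH^\vee,\ \ \cH/F,\ \ F^\vee,\ \ \cT^\vee,\ \ \psi_i,\ \ -\xi,\ \ b-2a\quad\text{have size at most }1.
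\end{equation}

\begin{Lemma}\label{degP}
The degrees of the components of $P$ add up to at most $g^{cg}$.
\end{Lemma}
\begin{pf}
We start on $\ol M_{g,n}$, where $n\le2g-2$. By Wolpert's theorems, $2\pi^2\kappa$ is the class of the Weil--Petersson form, and this form is standard in Fenchel--Nielsen coordinates. Every surface has a pants decomposition with lengths at most $cg$ (\cite{Bu92} Ch.~5), and there are at most $g^{cg}$ topological types of decompositions. Hence $\kappa^{3g-3+n}\le g^{cg}$.

Let $h$ be the tautological class on the bundle of rank one quotients of a nef bundle $\cE$ over some base $S$, and let $d$ be the dimension of the total space. For a nef class $\eta$ on $S$ we have
$$(h+\eta)^d\le2^d\,(c_1(\cE)+\eta)^{\dim S}.$$
Indeed, the powers of $h$ push forward to Segre classes, and $c_1(\cE)^k$ is the $k$-th Segre class plus other Schur classes, which are non-negative (\cite{La04} Section 8.3). Apply this to $b$ on $Q\to\PP(F)$, where $c_1(\cE)=N\lambda+(N-2)a$, and then to $a$ on $\PP(F)$, where $c_1(\cE)=(g-1)\lambda$. We obtain $\deg Q\le g^{cg}$.

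Over $M_{g,n}$, the space $P$ is the zero set of the jets of $\omega$ of order $m_i-1$ at the points $z_i$. These jets form a section of a successive extension of the line bundles $j\psi_i-\xi$ for $1\le j\le m_i$, which has size at most $2g$. Lemma \ref{bezout} finishes the proof.
\end{pf}

To extend the foliation we use the space $\ol B$ of multi-scale differentials (\cite{BCGGM}). It is a smooth proper Deligne--Mumford stack, $D=\ol B\setminus B$ is a normal crossing divisor, and $B\to\PP(F)$ extends to $\ol B$. The non-horizontal components $D_\Lambda$ of $D$ belong to two-level graphs $\Lambda$, each with a positive integer $k_\Lambda$, the least common multiple of its numbers of prongs. We need two facts from \cite{CMZ22} Sections 6 and 8.
\begin{itemize}
\item[i)] The isomorphism $\Hom(\xi,\cH/\xi)\to T_B$ given by period coordinates extends to a homomorphism into $T_{\ol B}(-\log D)\otimes\mathcal O(\sum k_\Lambda D_\Lambda)$.
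\item[ii)] The line bundle $(m_i+1)\psi_i-\xi$ is given by the sum of $k_\Lambda D_\Lambda$ over the graphs with $z_i$ on the lower level.
\end{itemize}

\begin{Prop}\label{degY}
For every $e$, the degrees of the irreducible components of $Y_e$ add up to at most $g^{cg}$.
\end{Prop}
\begin{pf}
Let $\ol P=Q\times_{\PP(F)}\ol B$. On $P$, the tangent bundle of the leaves is $\Hom(\xi,\cT/\xi)=2a-b$. By stability, every two-level graph has some $z_i$ on its lower level. So by i) and ii), the direction of the leaves defines a map from $\cN^{-1}$ to the pullback of $T_{\ol B}(-\log D)$, where
$$\cN=b-2a+\sum_{i=1}^n\bigl((m_i+1)\psi_i-\xi\bigr).$$
The logarithmic connection lifts it to the bundle of planes in $\cH$. The lift is tangent to $P$, hence to $\ol P$. We obtain a logarithmic derivation $\partial:\mathcal O_{\ol P}\to\cN$ which defines the foliation on $P$, and along which the connection on $\cH$ has no poles. Therefore the maps (\ref{theta}) extend to $\ol P$.

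By (\ref{sizes}), the size of $\cN$ is at most $6g$. So $\Theta$ is a section of a bundle of size at most $cg^3$, and both $f_e$ and $j^{\dim P}f_e$ are sections of bundles of size at most $cg^5$. On each component of $\ol P$, either $f_e$ vanishes identically or Lemmas \ref{bezout} and \ref{leaves} apply. By Lemma \ref{degP} the total degree is at most $(cg^5)^{8g}g^{cg}$.
\end{pf}

\section{Euler characteristics and discriminants}

\begin{Thm}\label{volume}
The sum of $|\chi(C)|$ over all isolated Teichm\"uller curves in genus $g$ is at most $g^{cg}$. The number of these curves and the number of rank two loci are at most $g^{cg}$, too. For large $g$ the curves with $r=3$ alone contribute at least $g^{g/3}$ to the sum.
\end{Thm}
\begin{pf}
Let $Z$ be a component of some $Y_e$ and $G=G(Z^\nu)$. Consider the non-zero symplectic subspaces $V$ that are preserved by $G$ and satisfy $\Sp(V)\subset G$. Two of them are equal or orthogonal, since each is invariant under the symplectic group of the other. So there are at most $g$ of them. The monodromy permutes them, and they define an \'etale cover $Z'\to Z^\nu$ of degree at most $g$, which carries a flat projector $\pi_V$.

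Let $\ol Z'$ be the normalization of $\ol Z$ in $Z'$. A flat endomorphism extends to the canonical extension in codimension one, so $\pi_V$ extends to $\ol Z'$ by normality. The restriction of $1-\pi_V$ to $\cT$ is a section of $\Hom(\cT,\cH)$, a bundle of size at most $2$. Its zero set is the locus $\{\ell\subset V\}$. By Lemma \ref{bezout}, the components of this locus have total degree at most $2^{8g}g\deg Z$. This bound also covers the components of $Z'$ on which the section vanishes identically.

By Prop.~\ref{extend}, for every isolated curve or rank two locus $M$, the variety $\widehat M$ is the image of one of these components under a finite map. There are at most $4^g$ choices of $(m_1,\dots,m_n)$ and at most $16g^2$ values of $e$. So Prop.~\ref{degY} yields
\begin{equation}\label{total}
\sum_M\deg\widehat M\le g^{cg}.
\end{equation}

Let $M=C$ be a curve. The Higgs field of $L_1$ is maximal (\cite{Mo06a} Lemma 3.1), so $\xi$ has degree $|\chi(\widehat C)|/2$ on it. The class $\alpha-\xi=2a+b+(\kappa-\lambda)$ is nef, and the generic stabilizer of $\widehat C$ has order at most $84g$. Hence $\deg\widehat C\ge|\chi(C)|/168g$. This proves the bound on the sum. The bound on the number follows, since $|\chi(C)|\ge1/6$ for a hyperbolic orbifold with a cusp.

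Let $M$ be a rank two locus. An automorphism of a curve in $\ol M_{g,n}$ has order at most $cg$ on each orbit of irreducible components. So there is an integer $k\le g^{cg}$, a factorial, such that $k\alpha$ descends to an ample line bundle on the coarse space of $Q$. Then $\deg\widehat M\ge k^{-5}/84g$, and (\ref{total}) bounds the number of these loci.

For the lower bound, let $(X_0,\omega_0)$ be a primitive Veech surface with $r\ge3$ and Veech group $\Gamma_0$. Let $\mathcal S$ be a finite $\Gamma_0$-invariant set of isomorphism classes of translation covers of $X_0$. These are Veech surfaces with the same trace field. Such a surface determines its covering of a primitive surface up to isomorphism (\cite{Mo06b} Thm.~2.6). So its Veech group is its stabilizer in $\Gamma_0$, and different $\Gamma_0$-orbits generate different curves. These curves therefore satisfy
\begin{equation}\label{covers}
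\sum|\chi(C)|\ \ge\ \tfrac12\,|\mathcal S|\cdot|\chi(\HH/\Gamma_0)|\ \ge\ |\mathcal S|/12.
\end{equation}

Take for $X_0$ Veech's double heptagon \cite{Ve89}, which has genus three, one zero and $r=3$. Let $\mathcal S$ consist of the connected covers of genus $g$ and degree $d=\lfloor(g-1)/2\rfloor\ge3$ that are unramified outside the zero. Send the standard generators $a_1,b_1,a_2,b_2,a_3,b_3$ of the fundamental group of the punctured surface to the permutations
$$(1\,2\,\dots\,d),\quad\varepsilon,\quad\sigma,\quad1,\quad\sigma',\quad1,$$
where $\sigma$ and $\sigma'$ are arbitrary. For $\varepsilon=1$ the cover is unramified and has genus $2d+1$. For $\varepsilon=(1\,2)$ the local monodromy is a $3$-cycle and the genus is $2d+2$. Dividing by conjugation we get $|\mathcal S|\ge d!$, and $d!/12\ge g^{g/3}$ for large $g$.
\end{pf}

\begin{Thm}\label{RM}
Over an isolated Teichm\"uller curve in genus $g$, in particular whenever $r\ge3$, there is an isogeny $A_1\times A_2\to\Jac(X)$ of degree at most $g^{cg^3}$, such that $A_1$ has dimension $r$ and real multiplication, with eigenform $\omega$, by an order in $K$ of discriminant at most $g^{cgr^2}$.
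\end{Thm}
\begin{pf}
Conjugate $\Gamma$ so that $\infty$ is a cusp of width one, with parabolic generator $\gamma_0$. Choose $\gamma\in\Gamma$ whose lower left entry has the smallest non-zero absolute value $s$. The horoball of height $1/s$ embeds into $C$ modulo $\gamma_0$, so $s\le2\pi|\chi(C)|$. The commutator of $\gamma_0$ and $\gamma$ is hyperbolic, of trace $t=2+s^2$. By Theorem \ref{volume}, $t\le g^{cg}$.

Let $\phi$ be an affine diffeomorphism with this derivative, and let $u=\phi^*+(\phi^*)^{-1}$ act on $H_\ZZ=H^1(X,\ZZ)$. By Section \ref{curves}, its eigenvalues have modulus at most $2t$. Let $W\subset H^1(X)$ be the image of $L_1\oplus\dots\oplus L_r$, a rational sub-Hodge structure. The lattices $W_\ZZ=W\cap H_\ZZ$ and $W^\perp_\ZZ=W^\perp\cap H_\ZZ$ define abelian subvarieties $A_1$ and $A_2$ of $\Jac(X)$.

On the planes $L_i$, the operator $u$ acts by the conjugates of $t$. So it induces an endomorphism of $A_1$ with eigenform $\omega$. The order $\ZZ[t]\subset K$ that it generates has discriminant at most $(4t)^{r(r-1)}\le g^{cgr^2}$.

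The degree of $A_1\times A_2\to\Jac(X)$ is
$$[H_\ZZ:W_\ZZ\oplus W_\ZZ^\perp]=[\pi_WH_\ZZ:W_\ZZ].$$
Let $q$ be the characteristic polynomial of $u$ on $W^\perp$. Since the eigenvalues $\rho^{\pm1}$ of $\phi^*$ are simple, $q(t)\ne0$, and so $q(u)$ is invertible on $W$. We have $q(u)\pi_WH_\ZZ=q(u)H_\ZZ\subset W_\ZZ$. The index is therefore at most
$$|\det(q(u)|_W)|\le(4t)^{4r(g-r)}\le g^{cg^3}.$$
\end{pf}

A point of a Veech surface is {\em periodic} if its orbit under the affine group is finite. For $r>1$, M\"oller bounded the number of such points by a rapidly growing function of $g$ (\cite{Mo06b} Cor.~3.6).

\begin{Cor}\label{periodic}
A Veech surface of genus $g$ with $r\ge3$ has at most $g^c$ periodic points.
\end{Cor}
\begin{pf}
The covering of the primitive surface has degree less than $g$ and sends periodic points to periodic points. So we may assume that the surface is primitive, with $p\ge2g$ periodic points. The double covers branched at $2g$ of these points have genus $3g-1$. By (\ref{covers}) and Theorem \ref{volume},
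$$(p/2g)^{2g}\le\binom p{2g}\le g^{cg}.$$
\end{pf}

\begin{Rem}\label{last}{\rm
If $2g+1$ is prime, the double regular $(2g+1)$-gon has genus $g$ and a trace field of discriminant $(2g+1)^{g-1}$. So the best bound for the discriminant in terms of $g$ alone that one could hope for is $g^{cg}$. Theorem \ref{RM} gives a bound of this shape for bounded $r$, but only $g^{cg^3}$ in general. The loss comes from generating the order by a single trace.}
\end{Rem}

\end{document}
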